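\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cl}{Claim}
\newtheorem{Lemma}{Lemma}
\newcommand{\rk}{\operatorname{rk}}

\title{Packing connected spanning subhypergraphs:\\ the sharp dependence on the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the theorem of Nash-Williams and Tutte, a $2k$-edge-connected graph has $k$ edge-disjoint connected spanning subgraphs. Frank, Kir\'aly and Kriesell showed that edge-connectivity $rk$ suffices in hypergraphs of rank $r$, while Bang-Jensen and Thomass\'e showed that some dependence on $r$ is unavoidable. We prove that the edge-connectivity needed is
$(1+o(1))\ln r/\ln\frac{k}{k-1}$
as $r\to\infty$, uniformly in $k\ge 2$ and regardless of the number of vertices. The proof rests on a packing theorem for modular flats of a matroid, which gives the same threshold for packing common spanning sets of $r$ arbitrary matroids. We also obtain the sharp threshold for packing element-disjoint Steiner trees, and a $(\ln t+2)$-approximation algorithm for the node-weighted Steiner tree problem with $t$ terminals, whose leading constant is optimal unless $\mathrm{P}=\mathrm{NP}$.
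\end{abstract}

\section{Introduction}

The tree packing theorem of Nash-Williams~\cite{NW} and Tutte~\cite{Tu} can be carried over to hypergraphs in two ways. In the first, one packs hypertrees, so that each hyperedge is used to join only two of its vertices. This problem was solved by Frank, Kir\'aly and Kriesell~\cite{FKK}, and Hoppenot, Martin and Szigeti~\cite{HMS} extended the solution to regular packings of rooted hyperforests with constraints on the roots. In the second, one packs connected spanning subhypergraphs, so that each hyperedge joins all of its vertices. This is the version that arises from Steiner trees and from set covers, and it is much less understood.

Let $f(k,r)$ be the least edge-connectivity that forces $k$ disjoint connected spanning subhypergraphs when all hyperedges have at most $r$ vertices. Hypertrees give $f(k,r)\le rk$~\cite{FKK}, and Bang-Jensen and Thomass\'e~\cite{BJT} proved that $f(2,r)$ is unbounded. Random colouring shows that edge-connectivity $O(k\ln n)$ suffices on $n$ vertices~\cite{CS,CCV}, but this says nothing about $f(k,r)$. Our main result is that, as $r\to\infty$,
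\[
f(k,r)=(1+o(1))\,\frac{\ln r}{\ln\frac{k}{k-1}}\qquad\text{uniformly in }k\ge2.
\]
Thus $f(2,r)\sim\log_2r$, and $f(k,r)\sim k\ln r$ when $k$ is also large. The lower bound comes from hypergraphs in which all hyperedges share a vertex, and where being connected just means covering every vertex. So, asymptotically, connecting the vertices costs no more than covering them.

We derive the upper bound from a theorem on modular flats, which plays the role that the base packing theorem of Edmonds~\cite{Ed} plays for graphs. It also applies to families of subspaces over any field and to common spanning sets of several matroids. We then turn to Steiner trees. We determine asymptotically the connectivity that forces $k$ element-disjoint Steiner trees. The counting step of our main proof also lowers the approximation ratio for node-weighted Steiner trees from $(1.35+\varepsilon)\ln t$~\cite{GK} to $\ln t+2$.

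Let us comment on the method. For covering problems, bounds that do not depend on $n$ come from the Local Lemma~\cite{EL,FHKS}. It does not apply directly here, because a hyperedge lies in an unbounded number of cuts. Instead, we round a fractional solution while maintaining a chain of flats, which is refined whenever a constraint becomes tight. At any moment, a hyperedge affects fewer than $r$ steps of the chain. The rounding is driven by a function that has no local maximum. Chains of this kind are familiar from principal partitions~\cite{Fu}, and rounding by counting dimensions goes back to Beck and Fiala~\cite{BF}. Our second-order argument is close in spirit to the potential function proofs of the Kadison--Singer theorem by Ezeunala and Jiang~\cite{EJ} and Kathuria~\cite{Ka}, although we use none of their results.

We look for an asymptotic answer because a good characterization is not to be expected: the packing problem is NP-complete already for $k=2$~\cite{FKK}. We claim no improvement for small rank, and no polynomial algorithm for the packing theorems.

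Section~\ref{sec:def} fixes the terminology and Section~\ref{sec:pre} collects the tools. Earlier theorems are recalled in Section~\ref{sec:prior}. The new theorems are stated in Section~\ref{sec:new} and proved in Section~\ref{sec:proofs}.

\section{Definitions}\label{sec:def}

\subsection{General definitions}

We write $[k]=\{1,\dots,k\}$ and $z^+=\max\{z,0\}$. For a vector $x\in\mathbb R^A$ and $T\subseteq A$, let $x(T)=\sum_{a\in T}x_a$, and let $\chi_T$ be the characteristic vector of $T$. A \textit{transversal} of a partition of $A$ is a set containing exactly one element of each class. For $k,r\ge2$, let
\[
\tau(k,r)=\frac{\ln r}{\ln\frac k{k-1}}.
\]
Note that
\begin{equation}\label{eq:tau}
(k-1)\ln r\le\tau(k,r)\le k\ln r.
\end{equation}

\subsection{Graphs and hypergraphs}

Parallel edges and hyperedges are allowed. Let $\mathcal G=(V,\mathcal E)$ be a hypergraph. Its \textit{rank} is the largest size of a hyperedge. For a partition $\mathcal P$ and a set $e$, we denote by $\mathcal P_e$ the family of members of $\mathcal P$ that intersect $e$, and we say that $e$ \textit{crosses} $\mathcal P$ if $|\mathcal P_e|\ge2$. We call $\mathcal G$ \textit{$\lambda$-edge-connected} if every partition of $V$ into two nonempty sets is crossed by at least $\lambda$ hyperedges, and \textit{connected} if this holds for $\lambda=1$. A subhypergraph is \textit{spanning} if its vertex set is $V$, and a \textit{packing} is a set of hyperedge-disjoint subhypergraphs. Thus $f(k,r)$ is the least integer $\lambda$ such that every $\lambda$-edge-connected hypergraph of rank at most $r$ has a packing of $k$ connected spanning subhypergraphs. To \textit{trim} a hyperedge is to replace it by an edge joining two of its vertices. A \textit{spanning hypertree} is a set of hyperedges that can be trimmed to a spanning tree on $V$.

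Let $G$ be a graph with a set $T$ of at least two \textit{terminals}. A \textit{Steiner tree} is a tree of $G$ containing $T$. The \textit{elements} of $G$ are its edges and its non-terminal vertices. The set $T$ is \textit{$\lambda$-element-connected} if any two terminals are joined by $\lambda$ element-disjoint paths. By Menger's theorem, this means that no two terminals can be separated by deleting fewer than $\lambda$ elements.

\subsection{Matroid theory}

Our matroids have finite rank, but their ground sets may be infinite. The rank function is denoted by $\rk$. A flat $e$ of a matroid $\mathsf M$ is \textit{modular} if
\begin{equation}\label{eq:mod}
\rk(e\cap Z)+\rk(e\cup Z)=\rk(e)+\rk(Z)\qquad\text{for every flat }Z.
\end{equation}
A \textit{system} on a finite index set $A$ is a matroid $\mathsf M$ together with a modular flat $e_a$ for each $a\in A$. A set $T\subseteq A$ \textit{spans} the system if $\bigcup_{a\in T}e_a$ has rank $\rk(\mathsf M)$. The system is \textit{$\lambda$-strong} if
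\begin{equation}\label{eq:strong}
\sum_{a\in A}\bigl(\rk(e_a\cup Z)-\rk(Z)\bigr)\ge\lambda\bigl(\rk(\mathsf M)-\rk(Z)\bigr)\qquad\text{for every flat }Z.
\end{equation}
By submodularity, a system with $k$ disjoint spanning sets is $k$-strong. In a finite family of systems on $A$, the \textit{load} of $a\in A$ is the sum of the ranks of the flats indexed by $a$. We have the following examples in mind.

\begin{itemize}
\item[(1)] Every flat of rank at most one is modular. In a direct sum, a union of modular flats of the summands is modular.
\item[(2)] In the matroid of a finite-dimensional vector space, every subspace is a modular flat.
\item[(3)] The flats of the graphic matroid of the complete graph on $V$ correspond to the partitions $\mathcal P$ of $V$, and have rank $|V|-|\mathcal P|$. The clique on a nonempty set $e\subseteq V$ is a flat of rank $|e|-1$. It meets the flat of $\mathcal P$ in rank $|e|-|\mathcal P_e|$ and increases its rank by $|\mathcal P_e|-1$, so it is modular. Hence a hypergraph is a system, and its spanning sets are the connected spanning subhypergraphs.
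\end{itemize}

\subsection{Chains}

Consider a system and a vector $y\in\mathbb R^A_{\ge0}$. A \textit{block} is a pair $B=(X,Y)$ of flats with $X\subsetneq Y$. We put
\[
\rho_B=\rk(Y)-\rk(X),\qquad d_B(a)=\rk(e_a\cap Y)-\rk(e_a\cap X),
\]
and we call
\[
\sigma_B(y)=\frac1{\rho_B}\sum_{a\in A}d_B(a)\,y_a
\]
the \textit{slope} of $B$. The block $B$ is \textit{$y$-balanced} if $\sigma_{(X,Z)}(y)\le\sigma_B(y)$ for every flat $Z$ with $X\subsetneq Z\subsetneq Y$. Such a flat $Z$ is \textit{tight} if equality holds. Since ranks are bounded integers, only finitely many distinct inequalities occur in this definition.

A \textit{chain} is a sequence of flats $Z_0\subsetneq\dots\subsetneq Z_n$ from the flat of rank zero to the ground set. Its blocks are the pairs $(Z_{i-1},Z_i)$. We say that $y$ is \textit{$t$-good} if there is a chain all of whose blocks are $y$-balanced and have slope at least $t$. The system is \textit{$t$-good} if $\chi_A$ is $t$-good.

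\section{Preliminary results}\label{sec:pre}

The following fact will be used several times.

\begin{cl}\label{cl:trace}
Let $P$ be a positive semidefinite quadratic form of trace at most $c$ on a Euclidean space, and let $s>0$. Then $P(z)\le s\|z\|^2$ holds on a subspace of codimension at most $c/s$.
\end{cl}

\begin{proof}
At most $c/s$ eigenvalues exceed $s$. Take the span of the eigenvectors of the other eigenvalues.
\end{proof}

We next list the properties of chains.

\begin{Lemma}\label{lem:chain}
The following hold for every system and every $y\in\mathbb R^A_{\ge0}$.
\begin{enumerate}[label=(\alph*)]
\item We have $0\le d_B(a)\le\rho_B$ for every block $B$, and the sum of $d_B(a)$ over the blocks of a chain is $\rk(e_a)$.
\item If $Z$ is tight in a $y$-balanced block $B=(X,Y)$, then $(X,Z)$ and $(Z,Y)$ are $y$-balanced, both have slope $\sigma_B(y)$, and $d_B=d_{(X,Z)}+d_{(Z,Y)}$.
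\item The vector $y$ is $0$-good. A $\lambda$-strong system is $\lambda$-good.
\item If $y$ is $t$-good and $y'\ge y$, then $y'$ is $t$-good.
\item If $y$ is $t$-good for some $t>0$, then the support of $y$ spans the system.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Clearly $d_B(a)\ge0$. By \eqref{eq:mod}, we have $\rho_B-d_B(a)=\rk(e_a\cup Y)-\rk(e_a\cup X)\ge0$. The sum telescopes.

(b) For a flat $Z'$, let $g(Z')=\sum_ay_a\rk(e_a\cap Z')-\sigma_B(y)\rk(Z')$. The hypothesis says that, among the flats between $X$ and $Y$, the function $g$ attains its maximum at $X$, at $Z$ and at $Y$. The assertions follow.

(c) Start from the flat of rank zero. As long as the current flat $X$ is not the ground set $E$, continue with a flat $Y\supsetneq X$ that maximizes $\sigma_{(X,Y)}(y)$. The block $(X,Y)$ is $y$-balanced, and its slope is at least $\sigma_{(X,E)}(y)\ge0$. If $y=\chi_A$ and the system is $\lambda$-strong, then $\sigma_{(X,E)}(y)\ge\lambda$ by \eqref{eq:mod} and \eqref{eq:strong}.

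(d) The set of $s\in[0,1]$ for which $y+s(y'-y)$ is $t$-good is a finite union of closed sets, and it contains $0$. Let $s$ be its largest element, and take a longest chain certifying this. By (b), no block of this chain has a tight flat. So the blocks remain balanced when $s$ is slightly increased, and their slopes do not decrease. Hence $s=1$.

(e) Let $W$ be the flat spanned by the flats $e_a$ with $y_a>0$, and suppose that $W$ is not the ground set. A chain certifying that $y$ is $t$-good has a block $B=(X,Y)$ with $X\subseteq W$ and $Y\not\subseteq W$. Let $Z=W\cap Y$. Then $X\subseteq Z\subsetneq Y$, and $e_a\cap Z=e_a\cap Y$ whenever $y_a>0$. As $\sigma_B(y)>0$, it follows that $Z\ne X$ and $\sigma_{(X,Z)}(y)>\sigma_B(y)$, a contradiction.
\end{proof}

For Steiner trees we rely on the following reduction; see also~\cite{CS}.

\begin{thm}[Hind, Oellermann~\cite{HO}]\label{thm:HO}
Let $T$ be $\lambda$-element-connected in a graph $G$, and let $e$ be an edge joining two non-terminals. Then $T$ is $\lambda$-element-connected in $G-e$ or in $G/e$.
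\end{thm}

We use it in the same way as Cheriyan and Salavatipour~\cite{CS}.

\begin{Lemma}\label{lem:red}
If $T$ is $\lambda$-element-connected in $G$, then one can find in polynomial time element-disjoint connected subgraphs of $G$ whose sets of terminals form a $\lambda$-edge-connected hypergraph on $T$.
\end{Lemma}

\begin{proof}
Apply Theorem~\ref{thm:HO} until no edge joins two non-terminals, deciding between deletion and contraction by flow computations. Each remaining non-terminal, together with its edges, stands for a connected subgraph of $G$, and so does each edge between two terminals. Keep the subgraphs that contain at least two terminals. For $\emptyset\ne X\subsetneq T$, the reduced graph has $\lambda$ element-disjoint paths from $X$ to $T-X$. Each of them passes from $X$ to $T-X$ through one of our subgraphs, and different paths use different subgraphs.
\end{proof}

\section{Prior results}\label{sec:prior}

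The theorem of Nash-Williams~\cite{NW} and Tutte~\cite{Tu} is the graphic case of the following one.

\begin{thm}[Frank, Kir\'aly, Kriesell~\cite{FKK}]\label{thm:FKK}
A hypergraph has a packing of $k$ spanning hypertrees if and only if every partition $\mathcal P$ of its vertex set is crossed by at least $k(|\mathcal P|-1)$ hyperedges.
\end{thm}

Theorem~\ref{thm:FKK} implies that $f(k,r)\le rk$. Arguments based on trimming, including those of~\cite{HMS}, cannot give a bound sublinear in $r$. Indeed, a $\lambda$-regular $r$-uniform hypergraph on $n$ vertices has only $\lambda n/r$ hyperedges, while each spanning hypertree needs $n-1$ of them.

The matroidal form of the tree packing theorem reads as follows in our terminology.

\begin{thm}[Edmonds~\cite{Ed}]\label{thm:Ed}
A system whose flats $e_a$ have rank at most one has $k$ disjoint spanning sets if and only if it is $k$-strong.
\end{thm}

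Once the rank is unbounded, no edge-connectivity is enough.

\begin{thm}[Bang-Jensen, Thomass\'e~\cite{BJT}]
For every $\lambda$ there is a $\lambda$-edge-connected hypergraph with no packing of two connected spanning subhypergraphs.
\end{thm}

On the positive side, one may pay a logarithm of the number of vertices.

\begin{thm}[Cheriyan, Salavatipour~\cite{CS}]\label{thm:CS}
There is a constant $C$ such that every $(Ck\ln n)$-edge-connected hypergraph on $n$ vertices has a packing of $k$ connected spanning subhypergraphs.
\end{thm}

C\u{a}linescu, Chekuri and Vondr\'ak~\cite{CCV} extended Theorem~\ref{thm:CS} to polymatroids, with the logarithm of the total rank as the loss. For dominating sets, Feige, Halld\'orsson, Kortsarz and Srinivasan~\cite{FHKS} replaced $\ln n$ by the logarithm of the maximum degree, with the optimal constant.

The closest result with a loss depending only on individual ranks that we know of is due to Kathuria~\cite{Ka}. It states that positive semidefinite complex matrices of rank at most $r$ and norm at most $\varepsilon$ that sum to the identity have a signed sum of norm at most $10^4\sqrt{\varepsilon\log(2r)}$. Our Lemma~\ref{lem:half} can be viewed as a matroidal counterpart of this statement.

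Finally, for the node-weighted Steiner tree problem with $t$ terminals, Klein and Ravi~\cite{KR} obtained the approximation ratio $2\ln t$. Guha and Khuller~\cite{GK} improved it to $(1.35+\varepsilon)\ln t$, which is the best ratio known to us. The problem contains set cover, so the ratio $(1-\varepsilon)\ln t$ cannot be achieved unless $\mathrm P=\mathrm{NP}$~\cite{DS}.

\section{New results}\label{sec:new}

All our packing results come from the following rounding theorem. Its hypothesis resembles that of the Local Lemma, with a whole system in place of a single event.

\begin{thm}\label{thm:round}
For every $\theta\in(0,1)$ there is a $\delta\in(0,1)$ with the following property. Let $q,\xi\in(0,1)$ and $w(x)=-\ln(1-qx)$. Let $A$ be partitioned into classes $A_i$ of size $k\ge2$. Let $\mathcal S_j=(\mathsf M_j,(e_{j,a})_{a\in A})$ be finitely many systems, where $\mathcal S_j$ is $K_j$-good with $K_j>0$, and let $t_j\ge0$. Suppose that, for every class $A_i$,
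\begin{equation}\label{eq:hyp}
\sum_j\sum_{a\in A_i}\rk(e_{j,a})\,\exp\Bigl(-\theta\Bigl(K_j\,w\bigl(\tfrac{1-\xi}k\bigr)-t_j\Bigr)\Bigr)<\xi^{1/\delta}.
\end{equation}
Then there is a transversal $T$ such that, for every $j$, the vector $\chi_T$ is $t'_j$-good in $\mathcal S_j$ for some $t_j'>t_j/w(1)$. In particular, $T$ spans every $\mathcal S_j$.
\end{thm}

Theorem~\ref{thm:round} is proved in Subsection~\ref{sub:round}. From it we obtain a packing theorem that is uniform in $k$. The light systems in its statement will be needed for hypergraphs.

\begin{thm}\label{thm:family}
For every $\varepsilon\in(0,1)$ there is an $r_0$ such that the following holds for all $r\ge r_0$ and $k\ge2$. Let $\lambda=(1+\varepsilon)\tau(k,r)$. Consider a finite family of systems on $A$, each declared heavy or light, such that
\begin{enumerate}[label=(\roman*)]
\item the heavy systems are $\lambda$-good, and every index has load at most $r$ in them,
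\item the light systems are $\varepsilon\lambda$-good, and every index has load at most $1$ in them.
\end{enumerate}
Then $A$ can be partitioned into $k$ sets, each of which spans all the systems.
\end{thm}

Theorem~\ref{thm:family} is proved in Subsection~\ref{sub:family}. For a single heavy system, it gives, by Lemma~\ref{lem:chain}(c), the following counterpart of Theorem~\ref{thm:Ed} for flats of large rank.

\begin{thm}\label{thm:flats}
For every $\varepsilon>0$ there is an $r_0$ such that the following holds for all $r\ge r_0$ and $k\ge2$. For a system whose flats $e_a$ have rank at most $r$ to have $k$ disjoint spanning sets, it is necessary that it be $k$-strong, and sufficient that it be $(1+\varepsilon)\tau(k,r)$-strong.
\end{thm}

By example (2), this applies to subspaces of dimension at most $r$ over any field. By example (1), it also shows that if each of $r$ matroids on a common finite ground set has at least $(1+\varepsilon)\tau(k,r)$ disjoint bases, then there are $k$ disjoint sets that are spanning in all of them. The construction of Subsection~\ref{sub:main} shows that $1+\varepsilon$ cannot be replaced by $1-\varepsilon$, even for matroids of rank one. We do not know whether Theorem~\ref{thm:flats} remains true for flats that are not modular.

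\medskip

We can now state our main result.

\begin{thm}\label{thm:main}
For every $\varepsilon>0$ there is an $r_0$ such that, for all $r\ge r_0$ and $k\ge2$,
\[
(1-\varepsilon)\,\tau(k,r)\le f(k,r)\le(1+\varepsilon)\,\tau(k,r).
\]
The lower bound holds already for hypergraphs on $r$ vertices.
\end{thm}

Theorem~\ref{thm:main} is proved in Subsection~\ref{sub:main}. In general, a $\lambda$-edge-connected hypergraph is only about $\lambda/2$-strong, so Theorem~\ref{thm:flats} alone would lose a factor of two. We recover it by combining Theorems~\ref{thm:FKK} and~\ref{thm:family}. As $f(k,r)$ is non-decreasing in $r$, we also get $f(k,r)=O(k\ln r)$ for all $k,r\ge2$, which contains Theorem~\ref{thm:CS}.

\begin{thm}\label{thm:steiner}
The least element-connectivity of a set of $t$ terminals that forces $k$ element-disjoint Steiner trees is $(1+o(1))\tau(k,t)$ as $t\to\infty$, uniformly in $k\ge2$.
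\end{thm}

The upper bound follows by applying Theorem~\ref{thm:main} to the hypergraph of Lemma~\ref{lem:red}, whose rank is at most $t$. For the lower bound, take the incidence graph of a hypergraph on $t$ vertices given by Theorem~\ref{thm:main}, with these vertices as terminals.

\medskip

Our last result concerns a single cheap Steiner tree. Let $G=(V,E)$ be a connected graph with terminal set $T$ and costs $c:V-T\to\mathbb Q_{\ge0}$. The cost of a Steiner tree is the total cost of its non-terminals. Let $\mathrm{LP}$ be the minimum of $\sum_vc(v)x_v$ over all $x\in[0,1]^{V-T}$ such that $x(S)\ge1$ for every $S\subseteq V-T$ whose deletion separates two terminals. Every Steiner tree has cost at least $\mathrm{LP}$.

\begin{thm}\label{thm:nwst}
A Steiner tree of cost at most $(\ln|T|+2)\,\mathrm{LP}$ can be found in polynomial time.
\end{thm}

Theorem~\ref{thm:nwst} is proved in Subsection~\ref{sub:nwst}, independently of Theorem~\ref{thm:round}.

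\section{Proofs}\label{sec:proofs}

It remains to prove Theorems~\ref{thm:round}, \ref{thm:family}, \ref{thm:main} and~\ref{thm:nwst}.

\subsection{Proof of Theorem \ref{thm:round}}\label{sub:round}

\begin{proof}
We set
\begin{equation}\label{eq:const}
\eta=\frac{1-\theta}2,\qquad\gamma=\frac{\eta^{3/2}}{16},\qquad\delta=\frac{\eta\gamma^2}8.
\end{equation}
A \textit{state} consists of a vector $x\in[0,1]^A$ and one chain in each system. We write $w(x)$ for the vector $(w(x_a))_{a\in A}$. Below, $B$ runs over the blocks of all the chains of the state, and $t_B=t_j$ if $B$ belongs to $\mathcal S_j$. Let
\begin{align*}
p_B(x)&=\exp\bigl(-\theta(\sigma_B(w(x))-t_B)\bigr),& c_{iB}&=\sum_{a\in A_i}d_B(a),\\
F_i(x)&=\sum_Bc_{iB}\,p_B(x),& R_i(x)&=1-F_i(x)^\delta.
\end{align*}
As the $c_{iB}$ are non-negative integers,
\begin{equation}\label{eq:barrier}
R_i(x)>0\ \text{ and }\ c_{iB}\ne0\quad\text{imply}\quad\sigma_B(w(x))>t_B.
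\end{equation}
A class is \textit{live} if $x$ is positive on at least two of its elements. A state is \textit{admissible} if
\begin{enumerate}[label=(\roman*)]
\item every block $B$ is $w(x)$-balanced and satisfies $\sigma_B(w(x))>t_B$,
\item $x(A_i)<R_i(x)$ for every live class $A_i$.
\end{enumerate}

There is an admissible state. Indeed, take $x_a=(1-\xi)/k$ for all $a$, and chains certifying that the systems are $K_j$-good. By Lemma~\ref{lem:chain}(a) and \eqref{eq:hyp}, we have $R_i(x)>1-\xi=x(A_i)$ for all $i$. The blocks are $w(x)$-balanced since $w(x)$ is a multiple of $\chi_A$. Each of them has positive slope, so it has $c_{iB}\neq0$ for some $i$, and (i) follows from \eqref{eq:barrier}.

Choose an admissible state in which the support of $x$ has minimum size and, subject to this, the number of blocks is maximum. If no class is live, then the support of $x$ is contained in a transversal $T$, and $\chi_T\ge w(x)/w(1)$. The theorem then follows from (i) and Lemma~\ref{lem:chain}(d),(e).

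Suppose therefore that the live classes are $A_1,\dots,A_m$ with $m\ge1$, and let $L$ be the set of their elements on which $x$ is positive. From now on, the chains and the coordinates outside $L$ are fixed, $i$ ranges over $[m]$, and $a$ ranges over $L$. Let
\[
\Psi(x)=\sum_{i}\ln\bigl(R_i(x)-x(A_i)\bigr).
\]
Each $F_i$ is either positive everywhere or identically zero, so $\Psi$ is smooth on the open set $\Omega\subseteq(0,1)^L$ where all the logarithms are defined. The next two claims contradict each other.

\begin{cl}\label{cl:max}
$\Psi$ has a local maximum in $\Omega$.
\end{cl}

\begin{proof}
Let $\mathcal K$ be the set of $x'\in[0,1]^L$ such that all blocks are $w(x')$-balanced and $x'(A_i)\le R_i(x')$ for all $i$. It is compact. Let $x^*$ maximize $\prod_i(R_i(x')-x'(A_i))$ on $\mathcal K$. The product is positive at $x$, so $R_i(x^*)>x^*(A_i)\ge0$ for all $i$. By \eqref{eq:barrier}, a block with $c_{iB}\ne0$ for some $i\in[m]$ has slope greater than $t_B$ at $x^*$. The slopes of the other blocks have not changed. Hence $x^*$, with the same chains, is an admissible state.

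By the minimality of the support, $x^*_a>0$ for all $a\in L$. Also $x^*_a<1$, since $R_i\le1$. So $x^*\in\Omega$. If some block had a tight flat for $w(x^*)$, we could insert this flat into the chain. By Lemma~\ref{lem:chain}(b), this would preserve (i) and all the values $F_i(x^*)$, contradicting the maximality of the number of blocks. So all the inequalities defining $\mathcal K$ are strict at $x^*$. Thus $x^*$ is an interior point of $\mathcal K$, and it is a local maximum of $\Psi$.
\end{proof}

\begin{cl}\label{cl:nomax}
$\Psi$ has no local maximum in $\Omega$.
\end{cl}

\begin{proof}
Let $x\in\Omega$ be a critical point of $\Psi$. We look for a direction in which the second derivative of $\Psi$ is positive. Put
\[
\mu_i=\frac1{R_i(x)-x(A_i)},\qquad\kappa_a=w'(x_a)=\frac q{1-qx_a},\qquad\alpha_{Ba}=\frac{d_B(a)}{\rho_B},
\]
and write $\mu_a=\mu_i$ for $a\in A_i$. We have $w''(x_a)=\kappa_a^2$ and, by Lemma~\ref{lem:chain}(a), $0\le\alpha_{Ba}\le1$. Let $\beta_i=\delta F_i(x)^{\delta-1}$, or $\beta_i=0$ if $F_i$ is identically zero. Since $F_i(x)<1$,
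\begin{equation}\label{eq:grad}
0\le\partial_aR_i=\theta\beta_i\kappa_a\sum_Bc_{iB}\,p_B\,\alpha_{Ba}\le\delta\kappa_a.
\end{equation}
With $\nu_B=\theta p_B\sum_i\mu_i\beta_ic_{iB}\ge0$, the equation $\partial_a\Psi=0$ reads
\begin{equation}\label{eq:crit}
\mu_a=\sum_i\mu_i\,\partial_aR_i=\kappa_a\sum_B\nu_B\,\alpha_{Ba}.
\end{equation}

We define a Euclidean norm and a positive semidefinite quadratic form on $\mathbb R^L$ by
\[
\|z\|^2=\sum_a\mu_a\kappa_az_a^2,\qquad P(z)=\theta\sum_B\nu_B\Bigl(\sum_a\alpha_{Ba}\kappa_az_a\Bigr)^2.
\]
Suppose that $z\in\mathbb R^L$ satisfies
\begin{equation}\label{eq:tangent}
z(A_i\cap L)=\sum_a(\partial_aR_i)\,z_a\qquad\text{for every }i,
\end{equation}
and let primes denote derivatives along $z$. Then $R_i(x)-x(A_i)$ has first derivative zero, so $\Psi''=\sum_i\mu_iR_i''$. As $s\mapsto s^\delta$ is concave, $R_i''\ge-\beta_iF_i''$. Moreover,
\[
-p_B''=\theta p_B\Bigl(\sum_a\alpha_{Ba}\kappa_a^2z_a^2-\theta\Bigl(\sum_a\alpha_{Ba}\kappa_az_a\Bigr)^2\Bigr).
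\]
By \eqref{eq:crit}, we get $\Psi''\ge\|z\|^2-P(z)$. It is therefore enough to find a solution $z$ of \eqref{eq:tangent} with $P(z)<\|z\|^2$.

In each live class choose two distinct elements $a_i,b_i\in L$ with $x_{b_i}\le1/2$. This is possible since $x(A_i)<1$, and it gives $\kappa_{b_i}\le2$. Write $\chi_a$ for $\chi_{\{a\}}$. Let $u_i$ and $v_i$ be the unit vectors in the directions of $\chi_{a_i}-\chi_{b_i}$ and $\chi_{b_i}$, respectively. The $u_i$ form an orthonormal basis of their span $U$, and the $v_i$ form an orthonormal basis of their span $W$. Define a linear map $Q:\mathbb R^L\to W$ by
\[
Qz=\sum_i\Bigl(\sum_a(\partial_aR_i)\,z_a\Bigr)\chi_{b_i}.
\]
For $u\in U$ and $v\in W$, the vector $z=u+v$ satisfies \eqref{eq:tangent} if and only if $v=Q(u+v)$.

By $\alpha_{Ba}^2\le\alpha_{Ba}$, \eqref{eq:grad} and \eqref{eq:crit}, we have for every $a\in L$
\[
P(\chi_a)\le\theta\mu_a\kappa_a=\theta\|\chi_a\|^2,\qquad
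\|Q\chi_a\|^2=\sum_i\mu_i\kappa_{b_i}(\partial_aR_i)^2\le2\delta\|\chi_a\|^2.
\]
The quadratic forms $P(z)$ and $\|Qz\|^2$ have non-negative coefficients. So the value of each of them at $\chi_{a_i}-\chi_{b_i}$ is at most the sum of its values at $\chi_{a_i}$ and $\chi_{b_i}$. It follows that, on each of $U$ and $W$, these forms have trace at most $\theta m$ and $2\delta m$, respectively.

We now apply Claim~\ref{cl:trace} twice in $U$ and twice in $W$. By \eqref{eq:const}, we have $\theta/(1-\eta)\le1-\eta$ and $2\delta/\gamma^2=\eta/4$. Hence there are subspaces $U'\subseteq U$ and $W'\subseteq W$ with $\dim U'\ge3\eta m/4$ and $\dim W'\ge m-\eta m/2$ such that
\begin{align*}
P(u)&\le(1-\eta)\|u\|^2,&\|Qu\|&\le\gamma\|u\|&&\text{for }u\in U',\\
P(v)&\le(4/\eta)\|v\|^2,&\|Qv\|&\le\gamma\|v\|&&\text{for }v\in W'.
\end{align*}
Since $\dim U'+\dim W'>m=\dim W$, the equation $v=Q(u+v)$ has a non-zero solution $(u,v)\in U'\times W'$. It satisfies $\|v\|\le\gamma(\|u\|+\|v\|)$, so $\|v\|\le2\gamma\|u\|$ and $u\ne0$. As $\sqrt P$ is a seminorm, for $z=u+v$ we obtain
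\[
\sqrt{P(z)}\le\Bigl(\sqrt{1-\eta}+\frac{4\gamma}{\sqrt\eta}\Bigr)\|u\|\le\Bigl(1-\frac\eta4\Bigr)\|u\|<(1-2\gamma)\|u\|\le\|z\|.
\]
This proves the claim.
\end{proof}

By Claims~\ref{cl:max} and~\ref{cl:nomax}, no class is live, and Theorem~\ref{thm:round} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:family}}\label{sub:family}

\begin{proof}
We first explain how Theorem~\ref{thm:round} produces a partition of $A$ into $k$ sets. We use the index set $A\times[k]$ with the classes $\{a\}\times[k]$. Each system is replaced by $k$ copies. In copy $c$, the index $(a,c)$ gets the flat $e_a$, and the indices $(a,c')$ with $c'\ne c$ get the flat of rank zero. Copies of a $K$-good system are $K$-good. A transversal is then a partition of $A$ into $k$ sets, and copy $c$ sees only the $c$-th set.

The left-hand side of \eqref{eq:hyp} grows with $k$. As in~\cite{FHKS}, we therefore begin by dividing $A$ into smaller parts when $k$ is large. This is done with the following lemma.

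\begin{Lemma}\label{lem:half}
There is an absolute constant $C$ with the following property. Let $r,K\ge1$, and let $\mathcal S_j$ be finitely many systems on $A$ with all loads at most $r$, where $\mathcal S_j$ is $K_j$-good and $K_j\le K$. Then $A$ can be partitioned into two sets such that the restriction of every $\mathcal S_j$ to each of them is $\bigl(K_j/2-C\sqrt{K\ln(4rK)}\bigr)$-good.
\end{Lemma}

\begin{proof}
Let $\delta$ be given by Theorem~\ref{thm:round} for $\theta=1/2$. Put $b=2+2/\delta$, $C=b+1$ and $\ell=\ln(4rK)>1$. If $K\le4\ell$, then $K_j/2-C\sqrt{K\ell}\le0$, and we are done by Lemma~\ref{lem:chain}(c). Otherwise let
\[
q=\xi=\sqrt{\ell/K},\qquad t_j=q(1-q)K_j/2-b\ell,
\]
so that $e^{-\ell}\le q<1/2$. We have
\begin{equation}\label{eq:half}
\frac{1-q}q\,t_j\ge\frac{K_j}2-qK-\frac{b\ell}q=\frac{K_j}2-C\sqrt{K\ell}.
\end{equation}
Thus the systems with $t_j<0$ may be ignored, again by Lemma~\ref{lem:chain}(c). We apply Theorem~\ref{thm:round} to the copies of the others, with $k=2$. Since $w(x)\ge qx$, the left-hand side of \eqref{eq:hyp} is at most
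\[
2re^{-b\ell/2}=2re^{-\ell}e^{-\ell/\delta}<\xi^{1/\delta}.
\]
The lemma now follows from \eqref{eq:half} and $w(1)\le q/(1-q)$.
\end{proof}

\noindent\textbf{Case 1: $k\le\ln^4r$.} Let $\xi=\varepsilon/20$, $\theta=q=1-\xi$ and $t_j=0$. Write $\Lambda=-\ln(1-1/k)\ge1/k$. The derivative of $-\ln(1-x)$ is at most $2$ on $[0,1/2]$, so
\[
\theta\,w\bigl(\tfrac{1-\xi}k\bigr)\ge(1-\xi)\bigl(\Lambda-\tfrac{4\xi}k\bigr)\ge(1-5\xi)\Lambda=\bigl(1-\tfrac\varepsilon4\bigr)\Lambda.
\]
As $\lambda\Lambda=(1+\varepsilon)\ln r$, we get $\theta\lambda\,w(\frac{1-\xi}k)\ge(1+\varepsilon/2)\ln r$. By (i) and (ii), the left-hand side of \eqref{eq:hyp} for the copies is at most
\[
k\bigl(r\cdot r^{-1-\varepsilon/2}+r^{-\varepsilon}\bigr)\le2r^{-\varepsilon/2}\ln^4r.
\]
This is less than $\xi^{1/\delta}$ when $r$ is large in terms of $\varepsilon$, and Theorem~\ref{thm:round} gives the required partition.

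\medskip
\noindent\textbf{Case 2: $k>\ln^4r$.} In this case, $o(1)$ refers to $r\to\infty$ and is uniform in $k$. Let $h$ be the least positive integer with $k'=\lceil k/2^h\rceil\le\ln^4r$. Then $k/2^h>(\ln^4r-1)/2$. Put $\lambda_i=\lambda/2^i$. By \eqref{eq:tau}, for large $r$,
\begin{equation}\label{eq:lambdah}
\lambda_h\ge\ln^4r\qquad\text{and}\qquad\frac{\lambda_h}{\tau(k',r)}\ge(1+\varepsilon)\frac{k-1}{2^hk'}=1+\varepsilon-o(1).
\end{equation}
We perform $h$ rounds, numbered $0,\dots,h-1$. In round $i$, we apply Lemma~\ref{lem:half} to each current part of $A$, with $K=\lambda_i$ and with $2r$ as the bound on the loads. After $i$ rounds there are $2^i$ parts. On each of them, the heavy systems are $(1-\varepsilon_i)\lambda_i$-good and the light systems are $(\varepsilon-\varepsilon_i)\lambda_i$-good, where
\[
\varepsilon_0=0,\qquad\varepsilon_{i+1}=\varepsilon_i+2C\sqrt{\ln(8r\lambda_i)/\lambda_i}.
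\]
Since $\lambda_i=2^{h-i}\lambda_h$, we have $\varepsilon_h=O\bigl(\sqrt{\ln(8r\lambda_h)/\lambda_h}\bigr)$, which is $o(1)$ by \eqref{eq:lambdah}. Hence, by \eqref{eq:lambdah} again, for large $r$ each final part satisfies (i) and (ii) with $k'$ and $\varepsilon/2$ in place of $k$ and $\varepsilon$. By Case 1, it can be partitioned into $k'$ sets that span all the systems. This gives $2^hk'\ge k$ such sets in total, and we merge the superfluous ones into one of the others.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:main}

\begin{proof}
Let $\varepsilon\in(0,1)$, and let $r$ be large in terms of $\varepsilon$.

We begin with the \textbf{upper bound}. Let $\lambda=(1+\varepsilon)\tau(k,r)$ and $\mu=\lceil\varepsilon\lambda\rceil$. We show that every $(\lambda+\mu)$-edge-connected hypergraph $\mathcal G=(V,\mathcal E)$ of rank at most $r$ has the required packing. This gives $f(k,r)\le(1+\varepsilon)^2\tau(k,r)+2$, which is enough as $\varepsilon$ is arbitrary and $\tau(k,r)\ge\ln r$.

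We construct a family of systems on $\mathcal E$ while contracting $\mathcal G$ to a single vertex. Suppose that the current hypergraph has $n\ge2$ vertices, and let $\mathcal E'$ be the set of its hyperedges that still have at least two vertices. Every vertex lies in at least $\lambda+\mu$ of them, so
\begin{equation}\label{eq:count}
\sum_{e\in\mathcal E'}(|e|-1)+|\mathcal E'|\ge(\lambda+\mu)n.
\end{equation}

Suppose first that $\sum_{e\in\mathcal E'}(|e|-1)\ge\lambda n$. For a vertex set $X$, put $g(X)=\sum_{e\in\mathcal E'}(|e\cap X|-1)^+$. Let $Y$ be a minimal set with $|Y|\ge2$ and $g(Y)\ge\lambda(|Y|-1)$. By minimality, every partition $\mathcal P$ of $Y$ with at least two members satisfies
\[
\sum_{e\in\mathcal E'}(|\mathcal P_e|-1)^+=g(Y)-\sum_{X\in\mathcal P}g(X)\ge\lambda(|\mathcal P|-1).
\]
So, by example (3), the sets $e\cap Y$ form a $\lambda$-strong system. We declare it heavy.

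Otherwise, \eqref{eq:count} gives $|\mathcal E'|\ge\mu n$. Let $Y$ be a minimal set with $|Y|\ge2$ that contains at least $\mu(|Y|-1)$ members of $\mathcal E'$. By minimality, every partition $\mathcal P$ of $Y$ is crossed by at least $\mu(|\mathcal P|-1)$ of these members. By Theorem~\ref{thm:FKK}, some of them can be trimmed to $\mu$ disjoint spanning trees on $Y$. The edges of these trees, indexed by the hyperedges they come from, form a $\mu$-strong system. We declare it light.

In both cases, unused indices get the flat of rank zero. We then contract $Y$ to a vertex and continue.

The contraction of $Y$ decreases the size of a hyperedge by at least the rank of its flat in the new system. So all loads are at most $r-1$. A hyperedge used in a light system is contained in $Y$, so it shrinks to a vertex and is never used again. So the loads in the light systems are at most $1$. By Lemma~\ref{lem:chain}(c) and Theorem~\ref{thm:family}, $\mathcal E$ can be partitioned into $k$ sets that span all the systems. By induction on the contractions, each of these sets connects any two vertices of $\mathcal G$ that have been identified. Hence it forms a connected spanning subhypergraph.

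\medskip

For the \textbf{lower bound} we use a standard random construction, as in~\cite{Al,FHKS}. Suppose first that $k\le\ln^2r$. Let $\lambda=\lfloor(1-\varepsilon)\tau(k,r)\rfloor$ and $N=4\lambda^2\le4\ln^6r$. Choose $\lambda$-element subsets $D_1,\dots,D_{r-1}$ of $[N]$ independently and uniformly at random. A fixed set $S\subseteq[N]$ with $|S|\le N/k$ is disjoint from $D_v$ with probability at least
\[
\Bigl(1-\frac1k-\frac\lambda N\Bigr)^\lambda\ge\Bigl(1-\frac1k\Bigr)^\lambda\Bigl(1-\frac{2\lambda}N\Bigr)^\lambda\ge\frac{r^{\varepsilon-1}}2.
\]
So the probability that some such $S$ intersects all the $D_v$ is at most $2^N\exp(-(r-1)r^{\varepsilon-1}/2)<1$. Fix a choice for which there is no such $S$.

On the vertex set $\{0,1,\dots,r-1\}$, take the hyperedges $\{0\}\cup\{v:j\in D_v\}$ for $j\in[N]$, omitting singletons. Every vertex $v\neq0$ lies in $\lambda$ hyperedges, all of which contain $0$, so this hypergraph is $\lambda$-edge-connected. Every connected spanning subhypergraph has more than $N/k$ hyperedges, so there is no packing of $k$ of them. Hence $f(k,r)\ge\lambda+1\ge(1-\varepsilon)\tau(k,r)$.

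If $k>\ln^2r$, we take this hypergraph for $k_0=\lfloor\ln r\rfloor$ and replace each hyperedge by $\lfloor k/k_0\rfloor$ copies. There are now at most $kN/k_0$ hyperedges, and a connected spanning subhypergraph still needs more than $N/k_0$ of them. By \eqref{eq:tau}, the edge-connectivity is at least
\[
\lfloor k/k_0\rfloor\,\lfloor(1-\varepsilon)(k_0-1)\ln r\rfloor\ge(1-2\varepsilon)\tau(k,r)
\]
for large $r$. As $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nwst}}\label{sub:nwst}

\begin{proof}
Let $n=|V|$, $t=|T|$ and $N=10n^2$. We compute an optimal solution $x$ of the linear program, whose constraints can be separated by minimum cut computations. We replace each non-terminal $v$ by $\lfloor(N+n)x_v\rfloor$ copies of cost $c(v)$, and keep one copy of each terminal. Any two copies of adjacent vertices are joined by $N$ parallel edges.

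In the new graph, $T$ is $N$-element-connected. Indeed, delete fewer than $N$ elements, and let $S$ be the set of non-terminals of $G$ with no remaining copy. Then $(N+n)x(S)-n<N$, so $x(S)<1$, and $S$ does not separate two terminals in $G$. Since each bundle of parallel edges between remaining vertices keeps an edge, the terminals are still connected.

By Lemma~\ref{lem:red}, we obtain an $N$-edge-connected hypergraph $(T,\mathcal E)$. Let $c_e$ be the cost of the subgraph corresponding to $e\in\mathcal E$. As these subgraphs are element-disjoint,
\begin{equation}\label{eq:total}
\sum_{e\in\mathcal E}c_e\le(N+n)\,\mathrm{LP}.
\end{equation}

We run the greedy algorithm for submodular covering~\cite{Wo}. Let $\mathcal P$ be the partition of $T$ into the components formed by the hyperedges chosen so far. While $|\mathcal P|\ge2$, choose a hyperedge $e$ crossing $\mathcal P$ that minimizes $c_e/(|\mathcal P_e|-1)$. We regard this step as $|\mathcal P_e|-1$ merges, and call the ratio the \textit{price} of each of them. The chosen hyperedges yield a Steiner tree of $G$ whose cost is at most the sum of the prices of all merges.

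For $z>0$, let $m(z)$ be the number of merges of price at least $z$. If $m(z)>0$, let $\mathcal P$ be the partition just before the first step of price at least $z$. Then $m(z)\le|\mathcal P|$. By the greedy choice, every hyperedge $e$ crossing $\mathcal P$ has $c_e\ge z$ and $|\mathcal P_e|-1\le\min\{t-1,\lfloor c_e/z\rfloor\}$. Counting as in \eqref{eq:count}, we get
\[
N\,m(z)\le\sum_{e\text{ crossing }\mathcal P}|\mathcal P_e|\le\sum_{e:\,c_e\ge z}\bigl(1+\min\{t-1,\lfloor c_e/z\rfloor\}\bigr).
\]
Integrating over $z$ and using \eqref{eq:total}, we find that the sum of the prices is
\[
\int_0^\infty m(z)\,dz\le\frac1N\sum_{e\in\mathcal E}c_e\Bigl(1+\sum_{j=1}^{t-1}\frac1j\Bigr)\le\Bigl(1+\frac1{10n}\Bigr)(\ln t+1.6)\,\mathrm{LP}.
\]
Since $t\le n$, this is at most $(\ln t+2)\,\mathrm{LP}$.
\end{proof}

\end{document}
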